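\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}[theorem]{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{setup}[theorem]{Setup}

\newcommand{\bA}{\mathbb{A}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\bK}{\mathbb{K}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bQ}{\mathbb{Q}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bZ}{\mathbb{Z}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
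\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\adj}{adj}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\Hess}{Hess}
\DeclareMathOperator{\Jac}{Jac}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\Nm}{Nm}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Proj}{Proj}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\vol}{vol}

\title[Optimal bounds for delta invariants]{Optimal lower bounds for delta invariants of weighted hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a well-formed quasi-smooth weighted hypersurface $X$ of degree $d$ and dimension $n\ge2$, other than a linear cone, satisfies $\delta(\cO_X(1))\ge (n+1)(n-1+a)/(n-1+d)$, where $a$ is the greatest common divisor of $d$ and any one weight. The bound is attained for every possible $(n,d,a)$. A smooth hypersurface in projective space attains it exactly when it has a generalized Eckardt point, as Abban and Zhuang expected.
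\end{abstract}

\maketitle

\section{Introduction}

The delta invariant $\delta(L)$ of an ample $\bQ$-line bundle $L$ on a klt variety measures how singular its basis type divisors can be. Its main use is as a test for K-stability: a klt Fano variety $X$ with $\delta(-K_X)>1$ is K-stable \cite{FO18,BJ20}.

For smooth Fano hypersurfaces $X_d\subset\bP^{n+1}$ with $d\ge3$, K-stability was proved in index $1$ and $2$ \cite{Fuj19,AZ22}, and when $n$ is at least the cube of the index \cite{AZ23}. More recently it was proved for $d\le4$ and for $n\le 2d$; see \cite{LX26}, which also reports on the work of Kong--Shen--Zhao--Zhao and Pan--Wu on cubics. Abban and Zhuang proposed a sharper picture. They computed the local delta invariant at a generalized Eckardt point, assuming that the base of the cone is K-semistable if it is Fano. They expected that such a point computes $\delta$, and that the hypersurfaces with such a point are those with the smallest $\delta$ \cite[Theorem 1.3 and the discussion after it]{AZ22}.

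For a quasi-smooth weighted hypersurface $X_d\subset\bP(a_0,\ldots,a_{n+1})$ with a weight $a_r>1$ dividing $d$, Sano and Tasin \cite[Theorem 1.1]{ST24} proved
\begin{equation}\label{eq:ST}
\delta(\cO_X(1))\ge\frac{(n+1)a_r}{d}.
\end{equation}
Campo, Fujita, Sano and Tasin \cite{CFST26} then obtained bounds in cases where no such weight exists, notably in index $1$ with at most two weights greater than $1$.

We replace \eqref{eq:ST} by the optimal bound and remove both assumptions on $a_r$.

\begin{theorem}\label{thm:main}
Let $X=X_d\subset\bP(a_0,\ldots,a_{n+1})$ be a well-formed quasi-smooth hypersurface of dimension $n\ge2$ which is not a linear cone. Fix any $r$ and put $a=\gcd(a_r,d)$. Then $a<d$ and
\[
\delta(\cO_X(1))\ge\frac{(n+1)(n-1+a)}{n-1+d}.
\]
For every $n\ge2$, every $d\ge2$ and every proper divisor $a$ of $d$, equality holds for
\[
(x_0^{d-1}x_1+x_1^d+\cdots+x_n^d+x_{n+1}^{d/a}=0)\subset\bP(1^{n+1},a).
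\]
\end{theorem}

Since $a<d$, this is strictly stronger than \eqref{eq:ST} whenever the latter applies. No Fano hypothesis is made. The bound is also attained by the singular hypersurfaces of degree $bk+1$ in $\bP(1^{n+1},b)$ whose local delta invariant at the vertex is shown in \cite{CFST26} to be $n(n+1)/(bk+n)$.

In ordinary projective space we also determine when equality holds. A point of $X\subset\bP^{n+1}$ is a \emph{generalized Eckardt point} if the tangent hyperplane section there is a cone with that point as a vertex.

\begin{theorem}\label{thm:eckardt}
Let $X\subset\bP^{n+1}$ be a smooth hypersurface of degree $d\ge2$, with $n\ge2$. Then
\[
\delta(\cO_X(1))\ge\frac{n(n+1)}{n+d-1},
\]
and equality holds if and only if $X$ has a generalized Eckardt point.
\end{theorem}

This confirms the expectation of Abban and Zhuang in all dimensions, and extends it beyond the Fano range. For K-stability we obtain the following.

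\begin{corollary}\label{c:stable}
In Theorem \ref{thm:main}, suppose that $X$ is Fano of index $\iota=\sum a_i-d$. If $\iota<(n+1)(n-1+a)/(n-1+d)$, then $X$ is K-stable. If the ambient space is $\bP(1^{n+1},a)$, then
\[
\delta(-K_X)\ge1+\frac{(d-a)(d-2)}{(n-1+d)\,\iota}.
\]
In particular, all smooth Fano hypersurfaces of degree $d\ge3$ in $\bP^{n+1}$ are K-stable.
\end{corollary}

\subsection{Low dimensional cases}
The table compares $(n+1)a/d$ with the minimum of $\delta(\cO_X(1))$ over the smooth members of a family, as given by Theorem \ref{thm:main}. The value for cubic surfaces was found in \cite{AZ22}.

\begin{center}
\begin{tabular}{|l|c|c|}
\hline
Family & $(n+1)a/d$ & minimum\\ \hline
$X_3\subset\bP^3$ & $1$ & $3/2$\\
$X_4\subset\bP^3$ & $3/4$ & $6/5$\\
$X_4\subset\bP^4$ & $1$ & $2$\\
$X_5\subset\bP^4$ & $4/5$ & $12/7$\\
$X_4\subset\bP(1^4,2)$ & $2$ & $8/3$\\
$X_6\subset\bP(1^4,3)$ & $2$ & $5/2$\\
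$X_6\subset\bP(1^5,2)$ & $5/3$ & $25/9$\\ \hline
\end{tabular}
\end{center}

\subsection{Structure of the paper and the ingredients}
Section \ref{s:prelim} reduces Theorem \ref{thm:main} to smooth hypersurfaces in $\bP(1^{n+1},a)$. Finite covers are used in \cite{ST24,CFST26}; by taking a general one we make the covering variety smooth.

In Section \ref{s:proj} we fix a valuation $v$ computing $\delta$ and study a generic finite projection of degree $d$. It produces a conjugate valuation $v'$ on the other $d-1$ sheets. This is a valuative form of Pukhlikov's residual construction \cite{Puk02}; see also \cite{dFEM03} for projections and log canonical thresholds. We differentiate in the parameters of the projection, in the spirit of \cite{EKL95}.

In Section \ref{s:delta} we show that if $v'(h)$ is much larger than $v(h)$, then the initial form of $h$ is divisible by a large power of the equation of the ramification divisor. A volume count with Okounkov bodies turns this into a bound for $\delta$. The main tool is the summation formula for multiplier ideals, whose use for combining valuations is due to Xu and Zhuang \cite{XZ21}. No finite generation of graded rings is needed. Section \ref{s:results} proves the results stated above.

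Theorem \ref{thm:main} uses a single weight, and we do not claim that it is optimal for each individual system of weights. It gives a positive answer to the following question when at most one weight exceeds $1$.

\begin{question}
Let $X_d\subset\bP(a_0,\ldots,a_{n+1})$ be smooth and well-formed, and not a linear cone. Is $\delta(\cO_X(1))\ge(n+1)(\sum a_i-2)/(n+d-1)$?
\end{question}

\section{Preliminaries}\label{s:prelim}

The ground field is $\bC$. We also use finitely generated extensions of $\bC$. Their algebraic closures are isomorphic to $\bC$, so the results we quote apply over them. Valuations are real unless stated otherwise, and a valuation \emph{on a ring} is nonnegative on it. We write $A(\mu)$ for the log discrepancy of a valuation $\mu$, as in \cite{JM12}.

\subsection{Weighted hypersurfaces and delta invariants}
Let $X=(F=0)$ be as in Theorem \ref{thm:main}. Put
\[
L=\cO_X(1),\qquad R=\bC[x_0,\ldots,x_{n+1}]/(F),\qquad C=\Spec R.
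\]
Quasi-smoothness means that $C\setminus\{0\}$ is smooth. We have $R_m=H^0(X,mL)$ and $K_X=-\iota L$ with $\iota=\sum a_i-d$; see \cite[Section 2]{ST24}. Put $N_m=\dim R_m$.

For a valuation $\mu$ on $X$ or on $R$, let $S_m(\mu)$ be the maximum of $\frac1{mN_m}\sum\mu(e_i)$ over the bases $(e_i)$ of $R_m$. It is attained by any basis compatible with the filtration defined by $\mu$. Any two filtrations of a finite dimensional vector space have a common compatible basis.

By \cite{BJ20}, $S(\mu)=\lim S_m(\mu)$ exists for valuations on $X$ with $A(\mu)<\infty$, and $\delta=\delta(L)$ is the infimum of $A/S$ over the nontrivial ones. The infimum is attained, and it is unchanged if only divisorial valuations are used. Also $\delta=\lim\delta_m$, where $\delta_m$ is the largest number such that $(X,\frac{\delta_m}{mN_m}\sum\Div e_i)$ is lc for all bases. Log canonical thresholds are constructible in families, so $\delta_m$ is unchanged by field extension.

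\begin{setup}\label{setup:smooth}
Let $n\ge2$, let $a$ be a proper divisor of $d$, and let $X\subset\bP(1^{n+1},a)$ be a quasi-smooth hypersurface of degree $d$ not containing $[0:\cdots:0:1]$. Then $X$ is smooth, and $L$ is a line bundle generated by $x_0,\ldots,x_n$. Put
\[
\fm=(x_0,\ldots,x_n)\subset R,\qquad \theta=\delta-\iota.
\]
Since $R$ is finite over $\bC[x_0,\ldots,x_n]$, every valuation $\mu$ on $R$ satisfies $\mu(g)\ge m\,\mu(\fm)$ for $g\in R_m$.
\end{setup}

\begin{lemma}\label{l:cover}
Let $X$ and $a$ be as in Theorem \ref{thm:main}. Then $a<d$, and $\delta(L)\ge\inf\delta(\cO_{X'}(1))$, where $X'$ runs over the hypersurfaces of Setup \ref{setup:smooth} with the same $n,d,a$.
\end{lemma}

\begin{proof}
Let $V\ne0$ be the coordinate subspace of $\bA^{n+2}$ corresponding to the weights divisible by $a$. The partial derivatives of $F$ in the other variables vanish on $V$ for degree reasons. Quasi-smoothness therefore gives $F|_V\neq0$. As $X$ is not a linear cone, this forces $a<d$.

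Let $\mu$ be a divisorial valuation on $X$, and let $c\in C\setminus\{0\}$ lie over a closed point of its centre. Take variables $s_0,\ldots,s_n$ of weight $1$ and $t$ of weight $a$. Let $\Phi\colon\bA^{n+2}\to\bA^{n+2}$ be given by general forms in $s,t$ of degrees $a_0,\ldots,a_{n+1}$.

For fixed $(s,t)$ with $s\ne0$, the linear map $\Phi\mapsto\Phi(s,t)$ is surjective. By generic smoothness, on $(s\neq0)$ the map $\Phi$ is transversal to $C\setminus\{0\}$, to $\{c\}$ and to $\{0\}$. By homogeneity it has no zero there. Moreover $\Phi(0,1)$ is a general point of $V$, so it is not in $C$. Thus $\Phi$ is finite, $X'=(F\circ\Phi=0)$ is as in Setup \ref{setup:smooth}, and $\Phi^{-1}(C)\to C$ is \'etale over $c$. Since $X$ is well-formed, $X'\to X$ is \'etale in codimension one near the corresponding points. So an extension $\mu'$ of $\mu$ whose centre contains one of them has $A(\mu')=A(\mu)$ \cite[proof of Proposition 5.20]{KM98}.

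Finally, $\Phi$ is flat, so the coordinate ring of $X'$ is a free graded $R$-module. Multiplying a homogeneous module basis by $\mu$-compatible bases of the spaces $R_m$ gives $S(\mu')\ge S(\mu)$. Hence $A(\mu)/S(\mu)\ge\delta(\cO_{X'}(1))$.
\end{proof}

\begin{lemma}\label{l:upper}
In Setup \ref{setup:smooth}, suppose that $F=x_1F'+G(x_2,\ldots,x_{n+1})$. Then $\delta\le(n+1)(n-1+a)/(n-1+d)$.
\end{lemma}

\begin{proof}
By smoothness, $F'$ is a unit at $[1:0:\cdots:0]$ and $x_2,\ldots,x_{n+1}$ are local coordinates there. The monomial valuation $\mu$ with weights $(1,\ldots,1,a)$ has $A(\mu)=n-1+a$ and $\mu(x_1)=d$. The monomials whose exponent of $x_{n+1}$ is less than $d/a$ form a basis of $R$. They give $S(\mu)\ge(d+n-1)/(n+1)$.
\end{proof}

\begin{lemma}\label{l:basic}
In Setup \ref{setup:smooth} the following hold, the first two also after a field extension.
\begin{enumerate}[(i)]
\item Let $u$ be a divisorial valuation on $R$, let $g_i\in R$ be homogeneous, and let $c_i\ge0$. If $(X,\sum c_i\Div g_i)$ is lc at the centre of $u$ on $X$, then
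\[
A_C(u)\ge\sum c_iu(g_i)+\Big(\iota-\sum c_i\deg g_i\Big)u(\fm).
\]
\item Let $v$ be a valuation on $X$ with $A(v)<\infty$. Suppose that a valuation $u$ satisfies $u\ge cv$ on homogeneous elements, with $c\ge0$. For homogeneous $g$ of positive degree,
\[
\liminf S_m(u)\ge cS(v)+\frac{u(g)-cv(g)}{(n+1)\deg g}.
\]
\item Every valuation computing $\delta$ is quasi-monomial.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The total space $\tilde C$ of $L^{-1}$ resolves $C$. Its zero section $E$ satisfies $A_C(E)=\iota$ and $\fm\cO_{\tilde C}=\cO(-E)$. The difference of the two sides is the log discrepancy of $u$ with respect to $E$ plus the pullback of $\sum c_i\Div g_i$ from $X$. This pair is lc at the centre of $u$.

(ii) Take a basis of $R_m$ compatible with $v$ and with the subspaces $g^jR_{m-j\deg g}$. An element $e$ divisible by $g^j$ has $u(e)\ge cv(e)+j(u(g)-cv(g))$. Now use $\frac1{mN_m}\sum_{j\ge1}N_{m-j\deg g}\to\frac1{(n+1)\deg g}$.

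(iii) Let $v$ compute $\delta$. The sequence of valuation ideals of $v$ has log canonical threshold at most $A(v)$. By \cite[Theorem 1.1]{Xu20}, a quasi-monomial valuation $u$ computes this threshold. After scaling, $u\ge v$ and $A(u)\le A(v)$. Then $S(u)\le S(v)$, so $u=v$ by (ii).
\end{proof}

\subsection{Valuations and multiplier ideals}
Let $\fd=\prod\fb_i^{c_i}$ be a formal product of ideals on a normal Gorenstein affine variety. A function $g$ lies in $\cJ(\fd)$ if and only if $A(\mu)+\mu(g)>\mu(\fd)$ for all divisorial $\mu$. The weak inequality then holds for every valuation centred in the smooth locus. We use the summation formula (\cite[Theorem 3.2]{Tak06}, \cite{JoM08})
\begin{equation}\label{eq:sum}
\cJ\big((\fb_1+\cdots+\fb_r)^c\big)=\sum_{c_1+\cdots+c_r=c,\ c_i\ge0}\cJ(\fb_1^{c_1}\cdots\fb_r^{c_r}).
\end{equation}
On smooth varieties we also use subadditivity, $\cJ(\fd^e)\subset\cJ(\fd)^e$ for integers $e\ge1$ \cite[Theorem 9.5.20]{Laz04}.

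\begin{lemma}\label{l:nearby}
Let $P$ be a polynomial ring and $v$ a nontrivial valuation on $P$ with $A(v)<\infty$. Let $x,p,g\in P$ be nonzero, with $v(x)=0$ and $x\mid g$. Assume that $v(p-xp')\le v(p)$ for all $p'\in P$. Then for all $\eps,\eps_1>0$ there is a divisorial valuation $u\ge v$ on $P$ such that $u(g)\le v(g)+\eps_1$ and
\[
A(u)+u(p)<A(v)+v(p)+u(x)+\eps\,(u(g)-v(g)).
\]
\end{lemma}

\begin{proof}
Put $c=A(v)+v(p)$. We may take $\eps$ small and rational. For a large integer $B$ there is an affine function $\psi$ with rational coefficients such that
\begin{gather*}
\psi(\tau)>c-\tau v(g)\ \text{ on }[-B,0],\qquad 0<\psi(\eps)<c-\eps v(g),\\
\psi(-B)<Bv(g)+(B-1)\eps_1.
\end{gather*}
Indeed, a small perturbation of $c-\tau v(g)+\frac{\eps_1}2(\frac\eps2-\tau)$ will do. For $M\gg0$ put
\[
\fa=\{h\in P: v(h)\ge M-A(v)\},\qquad \cJ_\tau=\cJ(\fa^{\psi(\tau)/M}\,g^{B+\tau}\,x).
\]
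If $0\le\tau\le\eps$, then $\cJ_\tau\subset(g^Bx)$. If $-B\le\tau\le0$, every $h\in\cJ_\tau$ satisfies
\[
v(h)\ge\psi(\tau)(1-A(v)/M)+(B+\tau)v(g)-A(v)>v(pg^B).
\]
By the assumption on $p$, we get $pg^B\notin\sum_\tau\cJ_\tau$. Clear denominators in the two products with $\tau=-B$ and $\tau=\eps$, and apply \eqref{eq:sum} to their sum. We obtain a divisorial valuation $u$ with
\begin{equation}\label{eq:ends}
A(u)+u(p)\le\psi(\tau)\,u(\fa)/M+\tau u(g)+u(x)\qquad\text{for }\tau=-B,\ \eps.
\end{equation}
The case $\tau=-B$ shows that $u(\fa)>0$, so we scale $u$ to have $u(\fa)=M$.

If $v(h)>0$, then $\cJ(h^{M/v(h)})\subset\fa$. Subadditivity gives $h^{\lceil eM/v(h)\rceil}\in\fa^e$ for all $e$, and hence $u(h)\ge v(h)$. So $u\ge v$, and in particular $u(x)\le u(g)-v(g)$. The two required inequalities now follow from the two cases of \eqref{eq:ends}.
\end{proof}

For a derivation $\xi$ and a valuation $\mu$ of a field, put $\mu(\xi)=\inf_g(\mu(\xi g)-\mu(g))$. Suppose that $\mu$ is quasi-monomial on a smooth variety, with \'etale coordinates $z_1,\ldots,z_N$ at its centre. Let $t_1,\ldots,t_N$ be coordinates on a model in which $\mu$ is monomial, and put $D_i=t_i\partial/\partial t_i$. Then
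\begin{equation}\label{eq:frame}
\begin{gathered}
\mu\Big(\sum c_iD_i\Big)=\min_i\mu(c_i),\\
\partial_{z_1}\wedge\cdots\wedge\partial_{z_N}=\phi\,D_1\wedge\cdots\wedge D_N\quad\text{with }\mu(\phi)=-A(\mu).
\end{gathered}
\end{equation}
In particular the infimum defining $\mu(\xi)$ is attained.

\begin{lemma}\label{l:thicken}
Let $\cO$ be the local ring of a smooth variety at the centre of a quasi-monomial valuation $\mu$. Let $\xi$ be a derivation of $\cO$ with $\mu(\xi)\le-w$, and let $\rho>0$. Then
\[
u(g)=\min_{j\ge0}\big(\mu(\xi^jg)+j\rho\big)
\]
is a valuation on $\cO$ with the same centre, and $A(u)\le A(\mu)-w+\rho$.
\end{lemma}

\begin{proof}
Extend $\mu$ to $\cO[[s]]$ by $\mu(\sum g_js^j)=\min(\mu(g_j)+j\rho)$. Then $u=\mu\circ\Phi$ for the ring homomorphism $\Phi=\exp(s\xi)$. This proves the first assertion.

Let $g_1,\ldots,g_N$ be nonzero rational functions and put $G_j=\Phi(g_j)$. By the chain rule, $\Jac_z(G)$ equals $\Phi(\Jac_z g)$ times a unit. Write $\xi=\sum c_iD_i$ with, say, $\mu(c_1)\le-w$. Since $\xi G_j=\partial_sG_j$, we have
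\[
\Jac_z(G)=(\phi/c_1)\det(\partial_sG,D_2G,\ldots,D_NG).
\]
By \eqref{eq:frame}, it follows that $\sum u(g_j)-u(\Jac_zg)\le A(\mu)-w+\rho$.

On a log smooth model, take for the $g_j$ equations of the boundary components $E_j$ through the centre of $u$, completed by units to \'etale coordinates. The left side becomes $\sum u(E_j)A(E_j)$. The supremum of these numbers over all models is $A(u)$ by definition.
\end{proof}

\begin{lemma}\label{l:socle}
Let $Y$ be a smooth projective variety of dimension $k$, and let $H$ be a big line bundle generated by $V\subset H^0(H)$. Let $f_0,\ldots,f_k\in H^0(eH)$ have no common zero, where $e\ge1$. Then some product of $(k+1)(e-1)$ elements of $V$ is not in the ideal $(f_0,\ldots,f_k)$ of $\bigoplus_m H^0(mH)$.
\end{lemma}

\begin{proof}
Put $W_j=H^0(K_Y+jH)$. By Kawamata--Viehweg vanishing, $K_Y+jH$ has no higher cohomology for $j>0$. The Koszul complex of $k+1$ general elements of $V$ then gives $VW_j=W_{j+1}$ for $j\ge k+1$. If the lemma failed, we would therefore have $W_{(k+1)e}=\sum f_iW_{ke}$. But the Koszul complex of the $f_i$ identifies $W_{(k+1)e}/\sum f_iW_{ke}$ with $H^k(K_Y)\ne0$.
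\end{proof}

\section{Generic projections of weighted hypersurfaces}\label{s:proj}

\begin{setup}\label{setup:proj}
In Setup \ref{setup:smooth}, let $v$ compute $\delta$ and put $A=A(v)=\delta S(v)$. Let $Z\subset X$ be its centre and put $k=\dim Z$. Let $\hat Z\subset C$ be the cone over $Z$, with ideal $I_Z$.

By Lemma \ref{l:basic}(iii), $v$ is monomial in local coordinates at a closed point of some model. Its weights define a linear form $\alpha$ on $\bR^n$. Order $\bZ^n$ first by $\alpha$ and then lexicographically. Taking the least exponent defines a valuation $\nu$ with value group $\bZ^n$ and residue field $\bC$, such that $v=\alpha\circ\nu$. Its centre is a closed point $z\in Z$.

Make a general linear change of $x_0,\ldots,x_n$, so that in particular $x_0(z)\neq0$. Let $o_1,\ldots,o_{n+1}$ be indeterminates. Writing $a_l=\deg x_l$ and $F_l=\partial F/\partial x_l$, put
\begin{gather*}
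\bK=\bC(o_1,\ldots,o_{n+1}),\qquad y_l=x_l-o_lx_0^{a_l},\qquad P=\bK[y_1,\ldots,y_{n+1}]\subset R_\bK,\\
Q(U)=F(U,y_1+o_1U^{a_1},\ldots,y_{n+1}+o_{n+1}U^{a_{n+1}})\in P[U],\\
f=Q'(x_0)=F_0+\sum_{l\ge1}a_lo_lx_0^{a_l-1}F_l.
\end{gather*}
Extend $v$ and $\nu$ to $E=\Frac R_\bK=\bC(X)(x_0,o)$ by giving a polynomial in $x_0,o$ the least value of its coefficients.
\end{setup}

The polynomial $Q$ has degree $d$ and leading coefficient $F(1,o)\in\bK^*$. Hence $R_\bK=P[U]/(Q)$ is free of rank $d$ over $P$, and $f$ defines the ramification divisor. We write $\Tr$ and $\Nm$ for the trace and norm, and put $\adj g=\Nm(g)/g\in R_\bK$.

The set $(F_0=\cdots=F_n=0)\subset X$ is finite, since $F_{n+1}$ has no zero on it. So it misses $(x_0=0)$, and $f$ is the generic member of a base point free linear system in $|(d-1)L|$.

\subsection{The conjugate valuation}
Write $Q=(U-x_0)Q_1$ and $E'=E[U]/(Q_1)$. Let $g\mapsto g^*$ be the involution of $E'$ over $P$ which exchanges $x_0$ and $U$.

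\begin{lemma}\label{l:conj}
The ring $E'$ is a field. Each $\mu\in\{v,\nu\}$ has a unique extension to $E'$, still written $\mu$, and this extension is unramified. Put $\mu'(g)=\mu(g^*)$. Then $\mu(f)=\mu'(f)=0$, and $\mu'$ vanishes on $R\setminus\{0\}$.
\end{lemma}

\begin{proof}
Let $\Omega$ be the residue field of $\mu$ on $\Frac R$, and let $c\in C(\Omega)$ be the reduction of $(x_l)$. Thus $c_0\ne0$. The reduction of $Q$ is $F(U,c_l+o_l(U^{a_l}-c_0^{a_l}))$. Where $U^a\ne c_0^a$, the arguments of $F$ identify its zero scheme in $\Spec\Omega[o,U]$ with an open subset of the integral scheme $C_\Omega$.

The reduction of $Q_1$ is not divisible by $U-c_0$, because $f(c)\ne0$. Suppose that it is divisible by $U-\zeta c_0$, with $\zeta^a=1$ and $\zeta\ne1$. Then $C_\Omega$ contains the affine space $(x_0=\zeta c_0,\ x_{n+1}=c_{n+1})$, and hence the hypersurface $c_0^ax_{n+1}=c_{n+1}x_0^a$. This is impossible since $d>a$.

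So the reduction of $Q_1$ is irreducible over $\Omega(o)$, the reduction of $Q$ is separable, and $(x_l^*)$ reduces to the generic point of $C_\Omega$. All the assertions follow.
\end{proof}

By uniqueness $v'=\alpha\circ\nu'$. Put
\[
\sigma=v'-v.
\]
This function is additive on products and vanishes on $P\setminus\{0\}$. The $d$ conjugates of $g\in R_\bK$ over $P$ have values $\mu(g),\mu'(g),\ldots,\mu'(g)$. Hence
\begin{equation}\label{eq:adj}
\nu(\adj g)=(d-1)\nu'(g),\qquad\sigma(\adj g)=-\sigma(g).
\end{equation}
In particular $\sigma(\adj g)>0$ for nonzero homogeneous $g\in I_Z$.

Let $\bar P\subset\bar R$ be the associated graded domains of $P\subset R_\bK$ with respect to $v$, and let $\bar g$ be the initial form of $g$. By Euler's formula, $\Tr(h/f)\in P$ for all $h\in R_\bK$. If $\sigma(h)>0$, then $\Tr h$ and $\Tr(h/f)$ have the same initial forms as $h$ and $h/f$. Thus
\begin{equation}\label{eq:trace}
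\sigma(h)>0\quad\Longrightarrow\quad\bar h\in\bar P\cap\bar f\bar P.
\end{equation}

\begin{lemma}\label{l:interp}
Let $u$ be a valuation on $R_\bK$ with $u\ge v$ on $P$. Let $t$ be the infimum of $(u(h)-v(h))/\sigma(h)$ over homogeneous $h$ with $\sigma(h)>0$. Then $t\ge0$, and $u\ge v+t\sigma$ on all homogeneous elements.
\end{lemma}

\begin{proof}
The characteristic polynomial of $g$ over $P$ shows that $u(g)\ge\min(v(g),v'(g))$. This gives $t\ge0$ and settles the case $\sigma(g)=0$. The case $\sigma(g)>0$ holds by definition. Let $\sigma(g)<0<\sigma(h)$. Then $(u-v)(g^ih^j)\ge0$ whenever $i\sigma(g)+j\sigma(h)\ge0$. Let $j/i$ decrease to $-\sigma(g)/\sigma(h)$, and take the infimum over $h$.
\end{proof}

\subsection{Varying the projection}
Let $-w$ be the minimum of $v(\xi)$ over the vector fields $\xi$ on $C$ which are regular at the generic point of $\hat Z$. It is finite by \eqref{eq:frame}. Differentiating a local coordinate that vanishes on $\hat Z$ shows that $w>0$.

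Let $\eta_l=\partial/\partial o_l$, with the $x_i$ fixed, so that $v(\eta_l)\ge0$. Extend it to $E'$, and put $\eta_l^*(g)=(\eta_l(g^*))^*$. Evaluating on the $o_i$ and $y_i$ gives
\begin{equation}\label{eq:eta}
\eta_l^*=\eta_l+\frac{x_0^{a_l}-U^{a_l}}{f}\,\xi_l,\qquad
\xi_l=f\frac{\partial}{\partial y_l}=\sum_{i\neq l}c_i\,(F_i\partial_{x_l}-F_l\partial_{x_i}),
\end{equation}
where $c_0=1$ and $c_i=a_io_ix_0^{a_i-1}$ for $i\geq1$. The number $v(\xi)$ does not change when a derivation $\xi$ is extended from $E$ to $E'$. Indeed, $1,U,\ldots,U^{d-2}$ reduce to a basis of the residue field extension, and $v(Q_1'(U))=0$. So on $E'$ we have
\begin{equation}\label{eq:weights}
v(\eta_l)=v'(\eta_l^*)\ge0,\qquad v'(\eta_l)=v(\eta_l^*)\ge-w.
\end{equation}

\begin{lemma}\label{l:integral}
Let $h\in R_\bK$ be homogeneous with $\sigma(h)>0$, and let $j\ge0$ be an integer. If $k\ge1$, assume that $jw<\sigma(h)$. Then $\bar h\,\bar x^{(d-1)j}/\bar f^{\,j}$ is integral over $\bar P$ for every $x\in P_1$ with $v(x)=0$.
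\end{lemma}

\begin{proof}
If $k=0$, then $\bar f$ is a scalar multiple of $\bar x^{d-1}$, and \eqref{eq:trace} suffices. Let $k\ge1$. Write $\bar R=B\otimes\bK$ with $B=\gr_vR$, and let $\eta_l$ act on the second factor. Let $\cG^s\subset\bar R$ be the span of the $\bar g$ with $g$ homogeneous and $\sigma(g)\ge s$. By \eqref{eq:trace} and \eqref{eq:weights},
\[
\cG^s\cG^{s'}\subset\cG^{s+s'},\qquad\eta_l\cG^s\subset\cG^{s-w},\qquad\cG^s\subset\bar P\cap\bar f\bar P\ \text{ for }s>0.
\]
After multiplying $h$ by a scalar, we may assume that $\bar h\in B[o]$.

The element $\bar f$ is a polynomial of degree one in $\Frac(B)[o]$. Its coefficients define a nonconstant map on $Z$, so it divides no nonzero element of $\bC[o]$. Hence $\ord_{\bar f}\ge1$ on $\cG^s$ for $s>0$. Suppose that $i=\ord_{\bar f}\bar h<j$, and choose $l$ with $\eta_l\bar f\ne0$. Then $\eta_l^i\bar h\in\cG^{\sigma(h)-iw}$ has order zero, a contradiction. So $\bar f^{\,j}$ divides $\bar h$ in $\Frac(B)[o]$.

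Fix $l$ with $\eta_l\bar f\neq0$ and replace $o_l$ by $o_l+s$. Then $\bar h$ becomes a polynomial
\[
\sum_ih_is^i=\bar h\prod_i(1+\beta_is),\qquad h_i\in\cG^{\sigma(h)-iw},
\]
and $j$ of the $\beta_i$ are equal to $\eta_l\bar f/\bar f$. Consider the elements $\bar h\prod_{i\in I}\beta_i$ with $|I|=j$. Their $e$-th elementary symmetric function is $\bar h^e$ times a symmetric form in the $\beta_i$, of total degree $ej$ and of degree at most $e$ in each variable. It is therefore an integer combination of products $h_{i_1}\cdots h_{i_e}$ with $i_1+\cdots+i_e=ej$. These lie in $\cG^{e(\sigma(h)-jw)}\subset\bar P$. Thus $\bar h(\eta_l\bar f/\bar f)^j$ is integral over $\bar P$.

The forms $f,\eta_1f,\ldots,\eta_{n+1}f$ have no common zero on $Z_\bK$. So $\bar x^{d-1}$ satisfies a homogeneous equation of integral dependence on their classes. Any Krull valuation $\mu$ of $\Frac\bar R$ which is nonnegative on $\bar P$ then satisfies $\mu(\bar x^{d-1})\ge\min\{\mu(\bar f),\min_l\mu(\eta_l\bar f)\}$. Hence it is nonnegative on $\bar h\bar x^{(d-1)j}/\bar f^{\,j}$, which proves integrality.
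\end{proof}

\begin{lemma}\label{l:polar}
Let $k\ge1$ and $0<t\le1/2$. Then $\hat Z_\bK\cap(f=0)$ is irreducible, and it is the centre of a valuation $u$ on $R_\bK$ with
\[
u\ge(1-t)v+tv',\qquad u(f)\ge tw,\qquad A(u)\le A.
\]
\end{lemma}

\begin{proof}
The universal member of a base point free system on $Z$ is a projective bundle over $Z$. This gives irreducibility. The generic point $\zeta$ of $\hat Z_\bK\cap(f=0)$ lies over the generic point of $\hat Z$. We regard $\zeta$ as a point of $C\times\Spec\bC[o]$.

\smallskip
\noindent\textbf{Step 1.} We show that $Q''(x_0)$ is a unit at $\zeta$. Let $c\in\hat Z$ be general. As $o$ varies subject to $f(c)=0$, the vector $(1,a_lo_lc_0^{a_l-1})$ runs over the vectors of $T_cC$ with first coordinate $1$. The value of $Q''(x_0)$ is the value on this vector of the quadratic form
\[
\Hess F+(a-1)F_{n+1}\,dx_{n+1}\,dx_0/x_0 .
\]
We must show that this form is nonzero on $T_cC$. If its second term is nonzero there, then $dx_0,\ldots,dx_n$ are coordinates on $T_cC$. The form then varies with the choice of $x_0$, so it is nonzero for a general choice. Otherwise the form is $\Hess F$. The gradient map of $F$ is finite, so its differential is injective on $T_c\hat Z$, which has dimension at least $2$. If $\Hess F$ vanished on $T_cC$, the image of $T_c\hat Z$ would lie in the line spanned by $dF$, which is absurd.

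\smallskip
\noindent\textbf{Step 2.} By the Euler relation, there is $l\ge1$ with $F_l\notin I_Z$. We use $f$ as a coordinate in place of $o_l$. Let $\cO_0$ be the local ring of $C\times\Spec\bC[o_i:i\ne l]$ at the generic point of the preimage of $\hat Z$. Let $\cO\subset E'$ be the local ring of $(Q_1=0)$ at the point $U=x_0$ over $\zeta$. By Step 1, $\cO$ is \'etale over $\cO_0[f]$, and $U-x_0$ is a unit times $f$. Thus $\cO\subset\cO_0[[f]]$. The involution preserves $\cO$ and is trivial on $\cO/(f)=\cO_0$.

For $g=\sum g_if^i\in\cO$ with $g_i\in\cO_0$, we have $v(g)=\min v(g_i)$, by uniqueness of the extension of $v$. Put
\[
\mu(g)=\min_i\,(v(g_i)+itw).
\]
This is a quasi-monomial valuation centred at the closed point, and $A(\mu)=A+tw$. Since $(g^*)_0=g_0$, we have $v(g_0)\ge v'(g)$. Apply this to $\partial_f^ig$, where $\partial_f=\eta_l/(a_lx_0^{a_l-1}F_l)$. By \eqref{eq:weights} we get $v(g_i)\ge v'(g)-iw$. Therefore
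\begin{equation}\label{eq:mu}
\mu\ge(1-t)v+tv'\quad\text{on }\cO.
\end{equation}

\smallskip
\noindent\textbf{Step 3.} The fields $F_i\partial_{x_l}-F_l\partial_{x_i}$, $i\neq l$, form a basis of the tangent sheaf of $C$ at the generic point of $\hat Z$. In $\xi_l$ they occur with independent coefficients, so $v(\xi_lg)=v(g)-w$ for some $g\in R$. Here $\xi_lg\in\cO_0$ and $\eta_lg=0$. By \eqref{eq:eta}, $\eta_l^*$ preserves $\cO$ and $\mu(\eta_l^*)\le-w$.

Apply Lemma \ref{l:thicken} with $\xi=\eta_l^*$ and $\rho=(1-t)w$. The resulting valuation $u$ has $A(u)\le A$ and $u(f)\ge\min(tw,\rho)=tw$. Finally, for $g\in\cO$, \eqref{eq:weights} and \eqref{eq:mu} give
\[
\mu(\xi^jg)+j\rho\ge(1-t)(v(g)-jw)+tv'(g)+j\rho=(1-t)v(g)+tv'(g).\qedhere
\]
\end{proof}

\section{Delta invariants and the ramification divisor}\label{s:delta}

We keep Setup \ref{setup:proj}. For each $m$, fix a basis $(e_{m,i})$ of $(R_\bK)_m$ compatible with both $v$ and $v'$. Put
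\[
b=\limsup_m\,(S_m(v)-S_m(v'))=\limsup_m\frac{-1}{mN_m}\sum_i\sigma(e_{m,i}).
\]
Let $T_R$ and $T_P$ be the suprema of $v(g)/\deg g$ over homogeneous $g$ of positive degree in $R_\bK$ and in $P$. Taking norms gives
\begin{equation}\label{eq:T}
v(g)+(d-1)v'(g)\le d\,T_P\deg g,\qquad\text{so}\qquad T_R\le d\,T_P.
\end{equation}
In particular $b$ is finite.

\begin{proposition}\label{p:polar}
If $k\ge1$ and $\theta<(k+1)(d-2)$, then
\[
\delta b\ge\frac{w}{d-1}\Big(d-2-\frac\theta{k+1}\Big).
\]
\end{proposition}

\begin{proof}
We work over the field $\bL$ generated by $k+1$ independent copies of the parameters $o$. The corresponding copies $f_0,\ldots,f_k$ of $f$ have no common zero on $Z_\bL$. So modulo $I_Z$, the elements $x_0^{d-1},\ldots,x_n^{d-1}$ satisfy homogeneous equations of integral dependence on the $f_i$, of some common degree $e$. For $\fc=(f_0,\ldots,f_k)^e+I_Z$, it follows that
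\begin{equation}\label{eq:c}
\mu(\fc)\le e(d-1)\mu(\fm)\quad\text{for every valuation $\mu$ on $R_\bL$}.
\end{equation}
Fix $0<t\le1/2$ with $(1-t)v(I_Z)\ge etw$. The proof of Lemma \ref{l:polar} is unaffected by extra parameters. It gives valuations $u_0,\ldots,u_k$ on $R_\bL$, one for each $f_i$. Let $\fp_i$ be the ideal of the centre of $u_i$.

Put $M=(k+1)(d-2)$. On a resolution of $Z$, the divisor of $f_i$ is reduced, so the elements of $\fp_i$ become divisible by $f_i$. Lemma \ref{l:socle} therefore gives a form $J$ of degree $M$ with
\begin{equation}\label{eq:J}
J\notin\fp_0+\cdots+\fp_k.
\end{equation}

We combine the $u_i$ as in \cite{XZ21}. Let $\fu_i^s$ be the ideal generated by the homogeneous elements with $u_i\ge s$. Define
\[
\fh_0^s=\fu_0^s,\qquad\fh_i^s=\sum_{s'+s''=s,\ s',s''\ge0}\fh_{i-1}^{s'}\cap\fu_i^{s''}.
\]
These filtrations are multiplicative, and $\fc\subset\fh_k^{etw}$. At each step we can use a basis compatible with $\fh_{i-1}$ and $\fu_i$. So there is a basis of $(R_\bL)_m$ whose product $G$ lies in $\fh_k^s$ with $s=mN_m\sum_iS_m(u_i)$.

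\begin{claim}\label{cl:sum}
If $\fb\subset\fh_i^s$ and $cs>(i+1)A$, then $\cJ(\fb^c)\subset\fp_0+\cdots+\fp_i$.
\end{claim}

\begin{proof}[Proof of Claim]
For $i=0$ this follows from $A(u_0)\le A$. Let $i>0$. By \eqref{eq:sum}, it suffices to treat $\cJ(\prod_j\fb_j^{c_j})$, where $\fb_j=\fh_{i-1}^{s_j'}\cap\fu_i^{s_j''}$, $s_j'+s_j''=s$ and $\sum c_j=c$. If $\sum c_js_j''>A$, this ideal lies in $\fp_i$. Otherwise $\sum c_js_j'>iA$. We then decrease the $c_j$ slightly to rational numbers, clear denominators, and use induction.
\end{proof}

For $m\gg0$, the number $\gamma=(M+\iota-\delta_m)/(e(d-1))$ is positive. Put $\fd=G^{\delta_m/(mN_m)}\fc^\gamma$. By Lemma \ref{l:basic}(i) and \eqref{eq:c}, every divisorial valuation $\mu$ on $R_\bL$ satisfies
\[
A_C(\mu)+\mu(J)\ge\frac{\delta_m}{mN_m}\mu(G)+(M+\iota-\delta_m)\mu(\fm)\ge\mu(\fd).
\]
The left side is positive, also when $\mu(\fm)=0$. So $J\in\cJ(\fd^{1-\eps})$ for all $0<\eps<1$. By \eqref{eq:J} and Claim \ref{cl:sum}, applied after rational approximation of the exponents,
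\[
\delta_m\sum_iS_m(u_i)+\gamma etw\le(k+1)A.
\]
Now $\liminf S_m(u_i)\ge S(v)-tb$. Letting $m\to\infty$ gives $(M-\theta)tw/(d-1)\le(k+1)t\delta b$.
\end{proof}

\begin{definition}\label{d:adm}
A pair $(\kappa,\lambda)$ of positive real numbers is \emph{admissible} if
\[
\kappa\le1,\qquad\lambda\le d-2-\theta,\qquad\lambda\le(d-1)\kappa\le d-2-\frac\theta{k+1}.
\]
\end{definition}

For an admissible pair and $k\ge1$, Proposition \ref{p:polar} gives $\kappa w\le\delta b$. The next result removes the auxiliary factor $\bar x^{(d-1)j}$ from Lemma \ref{l:integral}.

\begin{proposition}\label{p:div}
Let $(\kappa,\lambda)$ be admissible, and let $y\in P_1$ satisfy $v(y)=0$. Let $h\in R_\bK$ be homogeneous with $\sigma(h)>0$, and let $q\ge1$ be a real number with $q\delta b<\sigma(h)$. Let $i,j\ge0$ be integers with
\[
j\le\kappa q,\qquad i\ge((d-1)\kappa-\lambda)q.
\]
Then there is a nonzero homogeneous $c\in P$ with $\bar c\,(\bar h\bar y^i/\bar f^{\,j})^e\in\bar P$ for all $e\ge1$.
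\end{proposition}

\begin{proof}
Put $B_m=\frac{\delta_m}{mN_m}\sum_l\Div e_{m,l}$. The common zeros of $y_1,\ldots,y_n$ lie over the generic point of $\Proj\bC[x_0,\ldots,x_n]$, so they miss $Z_\bK$. Let $x$ be a very general $\bC$-linear combination of $y_1,\ldots,y_n$. Then $v(x)=0$. By Bertini's theorem, $(X_\bK,B_m+\Div x)$ is lc near $Z_\bK$ for every $m$.

By \eqref{eq:trace}, $\bar f$ is a ratio of initial forms of homogeneous elements of $P$. If $k\geq1$, we have $jw\le q\delta b<\sigma(h)$. So Lemma \ref{l:integral} gives a nonzero homogeneous $c\in P$ such that $\bar c\,(\bar h\bar y^i\bar x^{(d-1)j}/\bar f^{\,j})^e\in\bar P$ for all $e$.

Fix $e$, and replace $(h,q,i,j)$ by $(ch^e,eq,ei,ej)$. The hypotheses still hold. Let $N\ge0$ be least such that
\[
\bar x^N\bar h\bar y^i/\bar f^{\,j}=\bar p\quad\text{for some homogeneous }p\in P.
\]
We must show that $N=0$. Suppose that $N\ge1$, so that $\bar p\notin\bar x\bar P$.

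\smallskip
\noindent\textbf{Step 1.} We construct a valuation near $v$. Write $A_P$ for log discrepancies on $\Spec P$. Since $v(f)=0$, we have $A_P(v)=A$. Apply Lemma \ref{l:nearby} with $g=xy\Tr(h)$ and small $\eps,\eps_1$. We get a divisorial valuation $u\ge v$ on $P$ such that $D:=u(g)-v(g)\le\eps_1$ and
\begin{equation}\label{eq:near}
0\le u(p)-v(p)<A-A_P(u)+u(x)+\eps D.
\end{equation}
Some extension of $u$ to $R_\bK$ has $u(h)\le u(\Tr h)\le v(h)+\eps_1$, and we fix it. We have $A_C(u)=A_P(u)-u(f)$, and $u(\fm)\le u(x),u(y)\le\eps_1$. By Lemma \ref{l:interp},
\[
u\ge v+t\sigma\ge(1-t)v,\qquad0\le t\le\eps_1/\sigma(h).
\]
For small $\eps_1$ this has two consequences. First, homogeneous generators $g'$ of $I_Z$ satisfy $u(g')>u(\fm)\deg g'$, so the centre of $u$ on $X_\bK$ lies in $Z_\bK$. Second, the element $r=pf^j-x^Ny^ih$ has $v(r)>v(h)$, so $u(r)\ge u(x^Ny^ih)$. Therefore
\begin{equation}\label{eq:lowp}
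u(p)-v(p)\ge Nu(x)+t\sigma(h)+iu(y)-ju(f).
\end{equation}

\smallskip
\noindent\textbf{Step 2.} We use that $v$ computes $\delta$. Put
\[
W=u(f)-(\theta+1)u(\fm),\qquad\Lambda=\delta bt-W.
\]
Apply Lemma \ref{l:basic}(i) to $B_m+\Div x$ and let $m\to\infty$. We get
\[
A_C(u)\ge A-\delta bt+u(x)-(\theta+1)u(\fm),
\]
that is, $A-A_P(u)+u(x)\le\Lambda$. So \eqref{eq:near} gives
\begin{equation}\label{eq:upp}
0\le u(p)-v(p)<\Lambda+\eps D.
\end{equation}
Since $u(f)\ge(d-1)u(\fm)$, admissibility gives
\[
ju(f)-iu(y)\le q\kappa\big(u(f)-(d-1)u(\fm)\big)+q\lambda u(\fm)\le qW.
\]
Put $\gamma=\sigma(h)-q\delta b>0$. Then \eqref{eq:lowp} yields $u(p)-v(p)\ge u(x)+\gamma t+q\Lambda$. Together with \eqref{eq:upp} and $q\ge1$, this implies
\begin{equation}\label{eq:last}
u(x)+\gamma t<q\eps D.
\end{equation}

\smallskip
\noindent\textbf{Step 3.} We bound $D$. Put $c_1=\delta/((n+1)\deg g)$. Lemma \ref{l:basic}(i) and (ii) give $A_C(u)+\theta u(\fm)\ge(1-t)A+c_1D$. On the other hand, $A_C(u)\le A+u(x)+\eps D$ by \eqref{eq:near}. Hence
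\[
(c_1-\eps)D\le(1+|\theta|)u(x)+At.
\]
The numbers $c_1,\gamma,q$ do not depend on $\eps$. For small $\eps$ this contradicts \eqref{eq:last}.
\end{proof}

\subsection{The volume estimate}
For $s>0$ consider the semigroups
\begin{align*}
\Gamma&=\{(m,\nu(p)):0\ne p\in P_m\},\\
\Gamma_s&=\{(m,\nu(h)):0\ne h\in(R_\bK)_m,\ \sigma(h)>sm\}.
\end{align*}
Let $\Delta,\Delta_s\subset\bR^n$ be the slices at $m=1$ of the closed cones they span. By \eqref{eq:trace} we have $\Gamma_s\subset\Gamma$, and $\Gamma_s\neq\emptyset$ for small $s$. If $h$ defines a point of $\Gamma_s$, then so does $gh^e$, for any nonzero homogeneous $g$ and $e\gg0$. So $\Gamma$ and every nonempty $\Gamma_s$ generate $\bZ^{n+1}$.

These semigroups have $O(m^n)$ points at level $m$. By \cite[Section 1]{KK12}, the slices are therefore compact, and the number of points at level $m$ is asymptotic to $m^n$ times the volume of the slice. Since $\Gamma$ has $\dim P_m$ points at level $m$, we get $N_m\sim d\vol(\Delta)m^n$. Put $\omega(s)=\vol(\Delta_s)/\vol(\Delta)$.

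\begin{lemma}\label{l:count}
Let $n_m^+(s)$ and $n_m^-(s)$ be the proportions of the $e_{m,i}$ with $\sigma>sm$ and with $\sigma<-sm$, respectively. Then
\[
\liminf_m n_m^+(s)\ge\frac{\omega(s)}d,\qquad\limsup_m n_m^-(s)\le\frac{d-1}d\,\omega\Big(\frac s{d-1}\Big).
\]
\end{lemma}

\begin{proof}
Let $h$ have degree $m$ and $\sigma(h)>sm$. The basis elements contributing to $\bar h$ have $v=v(h)$ and $v'\ge v'(h)$, so they have $\sigma>sm$. Thus the span of the $e_{m,i}$ with $\sigma>sm$ realizes every point of $\Gamma_s$ at level $m$. This gives the first inequality.

For $c\in\bR$, let $V_c$ be the span of the $e_{m,i}$ with $v'=c$ and $\sigma<-sm$. Every nonzero $g\in V_c$ has $v'(g)=c$ and $\sigma(g)<-sm$. By \eqref{eq:adj}, $\nu'(g)$ is a lattice point of $m\Delta_{s/(d-1)}$. The involution maps $\bK(X)$ into $\bK(X)(U/x_0)$, so the residue field of $\nu'$ on $\bK(X)$ has degree at most $d-1$ over $\bK$. Hence $\nu'$ takes at least $\dim V_c/(d-1)$ values on $V_c$. Different $c$ give different values, and the second inequality follows.
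\end{proof}

\begin{proposition}\label{p:volume}
Let $(\kappa,\lambda)$ be admissible. Then $b>0$ and
\begin{equation}\label{eq:key}
\lambda\le\frac{(d-2)\,\delta}{n+1}.
\end{equation}
With $s_0=\delta b/\lambda$, we have $\Delta_s\subset(1-s/s_0)\Delta$ for $s\le s_0$, and $\Delta_s=\emptyset$ for $s>s_0$. If equality holds in \eqref{eq:key}, then:
\begin{enumerate}[(i)]
\item $\Delta_s\ne\emptyset$ for all $s<s_0$, and $T_R\ge(d-1)s_0$;
\item $k=0$ or $\lambda=(d-1)\kappa$.
\end{enumerate}
\end{proposition}

\begin{proof}
In the situation of Proposition \ref{p:div}, the point
\[
\big(\deg h+i-(d-1)j,\ \nu(h)+i\nu(y)\big)
\]
lies in the closed cone spanned by $\Gamma$, because $\nu(f)=0$. Take $j$ as large and $i$ as small as allowed. The first coordinate is then $\deg h-\lambda q+O(1)$. If $b\le0$, we could let $q\to\infty$ and make it negative. So $b>0$.

If $\sigma(h)>s\deg h$, apply this to $h^e$ with $q=es\deg h/(\delta b)$, and let $e\to\infty$. We find that $s\le s_0$ and
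\begin{equation}\label{eq:incl}
\Delta_s+\frac{s\,((d-1)\kappa-\lambda)}{\delta b}\,\nu(y)\subset(1-s/s_0)\Delta.
\end{equation}
For $y=y_1$ we have $\nu(y)=0$. This gives the stated inclusion, and so $\omega(s)\le(1-s/s_0)^n$ on $(0,s_0]$.

We have $S_m(v)-S_m(v')=\int_0^\infty(n_m^-(s)-n_m^+(s))\,ds$, and $n_m^-(s)=0$ for $s\ge T_R$. By Lemma \ref{l:count} and Fatou's lemma,
\begin{align*}
b&\le\frac{d-1}d\int_0^{T_R}\omega\Big(\frac s{d-1}\Big)ds-\frac1d\int_0^{s_0}\omega(s)\,ds\\
&\le(d-2)\int_0^{s_0}\omega(s)\,ds\le\frac{(d-2)s_0}{n+1}.
\end{align*}
Dividing by $b$ gives \eqref{eq:key}.

If equality holds, then $d\ge3$, $\omega(s)=(1-s/s_0)^n$ almost everywhere on $(0,s_0)$, and $T_R\ge(d-1)s_0$. This proves (i), and shows that $\Delta_s=(1-s/s_0)\Delta$ for some $s\in(0,s_0)$. If $k\ge1$, some $\bK$-linear combination $y$ of $y_1,\ldots,y_n$ vanishes at $z$ but not on $Z_\bK$. Then $v(y)=0$ and $\nu(y)\ne0$. A compact set cannot contain a nontrivial translate of itself, so \eqref{eq:incl} forces $\lambda=(d-1)\kappa$.
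\end{proof}

\section{Main results}\label{s:results}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemma \ref{l:cover}, we may assume Setup \ref{setup:smooth}, and then Setup \ref{setup:proj}. Put $\lambda_0=(d-2)\delta/(n+1)$. Since $\iota=n+1+a-d$, we have
\begin{equation}\label{eq:num}
d-2-\theta-\lambda_0=n-1+a-\frac{n-1+d}{n+1}\,\delta.
\end{equation}
Suppose that the bound fails. Then $\lambda_0<d-2-\theta$. Also $\delta<n+1$, so $\lambda_0\le d-2$. A convex combination of these inequalities gives $\lambda_0<d-2-\theta/(k+1)$. Thus $(\lambda/(d-1),\lambda)$ is admissible for $\lambda$ slightly larger than $\lambda_0$. This contradicts \eqref{eq:key}.

The hypersurface displayed in the theorem is quasi-smooth, and Lemma \ref{l:upper} gives the opposite inequality for it.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:stable}]
We have $\delta(-K_X)=\delta(L)/\iota$. For $\iota=n+1+a-d$, use the identity $(n+1)(n-1+a)-(n-1+d)\iota=(d-a)(d-2)$.
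\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:eckardt}]
The inequality is the case $a=1$ of Theorem \ref{thm:main}. If $X$ has a generalized Eckardt point, equality holds by Lemma \ref{l:upper}. Conversely, assume equality. Every point of a quadric is a generalized Eckardt point, so let $d\ge3$.

We use Setup \ref{setup:proj}. By \eqref{eq:num}, the number $\lambda=(d-2)\delta/(n+1)$ equals $d-2-\theta$. Hence $\theta>0$ and $\delta+\lambda=n$. Define $\kappa$ by $(d-1)\kappa=d-2-\theta/(k+1)$. The pair $(\kappa,\lambda)$ is admissible and gives equality in \eqref{eq:key}. By Proposition \ref{p:volume}(ii), $k=0$.

Thus \emph{every valuation computing $\delta$ is centred at a closed point}. The same holds over $\bar\bK\cong\bC$.

\smallskip
\noindent\textbf{Step 1.} We show that $nT_P\le A$. Suppose not. Work over $\bar\bK$ on the chart $\bA^n=(y_1\ne0)$ of $\bP^n=\Proj P_{\bar\bK}$, with the image of $z$ as origin. For real $e>A/T_P$, let $\fc(e)_\ell$ be the ideal generated by the polynomials $p$ with $\deg p\le\ell e$ and $v(p)\ge\ell A$.

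The asymptotic multiplier ideal of $\fc(e)_\bullet$ vanishes at the origin. It is the multiplier ideal of an effective $\bQ$-divisor $B$ of degree at most $e$. Let $H_\infty=(y_1=0)$. If $e<n$, then $-(K_{\bP^n}+B+H_\infty)$ is ample, so the non-klt locus of $B+H_\infty$ is connected by Nadel vanishing. The origin is therefore not an isolated zero. The zero sets decrease as $e$ increases, so they contain a common irreducible curve $\Xi\ni0$ for all $e<n$.

For a valuation $\mu$ whose centre contains $\Xi$, and $0<s<T_Pe$, put
\[
\Psi_\mu(e,s)=\inf\{\mu(p)/\ell:\ \ell\ge1,\ \deg p\le\ell e,\ v(p)\ge\ell s\}.
\]
This function is convex and homogeneous, nonincreasing in $e$, and nondecreasing in $s$. By \cite[Corollary 6.9 and Theorem 7.3]{JM12}, the reciprocal of the log canonical threshold of $\fc(e)_\bullet$ at the generic point of $\Xi$ is $\sup_\mu\Psi_\mu(e,A)/A(\mu)$, and the supremum is attained if it is positive. It is a finite convex function of $e$, hence continuous, and it is at least $1$ for $e<n$. So some nontrivial $\mu$ has $A(\mu)\le\Psi_\mu(n,A)$.

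Take a supporting linear function of $\Psi_\mu$ at $(n,A)$. Its coefficient of $s$ is positive, because $\Psi_\mu(n,A)>0$. After scaling $\mu$, we obtain $\tau\ge0$ with
\[
\mu(p)\ge v(p)-\tau\deg p\ \text{ for all }p,\qquad A(\mu)\le A-n\tau.
\]
The projection is \'etale at $z$. So $\mu$ lifts to a valuation on $X_{\bar\bK}$, still written $\mu$, with the same log discrepancy and with a positive dimensional centre containing $z$.

Let $u$ be the graded valuation on $R_\bK$ with $u(g)=\mu(g)+\tau\deg g$ for homogeneous $g$. Then $u\ge v$ on $P$. We estimate the number $t$ of Lemma \ref{l:interp}. By Proposition \ref{p:volume}, for each $s<s_0$ there is a homogeneous $h$ with
\[
\sigma(h)>s\deg h,\qquad v(h)\le(1-s/s_0)T_P\deg h.
\]
Also $\mu(h)\le A(\mu)\mult_zh\le A(\mu)v(h)/v(\fm_z)$, where $\fm_z$ is the maximal ideal of $z$. Letting $s\to s_0$ gives $t\le\tau/s_0$. Hence $S(\mu)+\tau\ge S(v)-\tau b/s_0$, and so
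\[
\delta S(\mu)\ge A-\tau(\delta+\lambda)=A-n\tau\ge A(\mu).
\]
Thus $\mu$ computes $\delta$ and is not centred at a closed point, a contradiction.

\smallskip
\noindent\textbf{Step 2.} We identify $v$. Write $g\in R_\bK$ as $\sum_{i<d}p_ix_0^i$ with $p_i\in P$. Each $p_i$ has the form $\Tr(gg_i/f)$ with $g_i\in R_\bK$, so $\min(v(g),v'(g))\le\min_iv(p_i)$. The average of $\min(v,v')/m$ over the $e_{m,i}$ is therefore asymptotically at most the mean $S_P$ of $\alpha$ on $\Delta$. We have $0\in\Delta$ and $\alpha\le T_P$ on $\Delta$. Integration along rays gives $S_P\le nT_P/(n+1)$, with equality only if
\begin{equation}\label{eq:cone}
\Delta=\bR_{\ge0}\Delta\cap(\alpha\le T_P).
\end{equation}
Now $v=\min(v,v')+\max(-\sigma,0)$. By Lemma \ref{l:count}, Proposition \ref{p:volume}, \eqref{eq:T} and Step 1,
\begin{align*}
S(v)&\le S_P+\frac{(d-1)^2s_0}{d(n+1)}\le\frac{nT_P}{n+1}+\frac{(d-1)T_R}{d(n+1)}\\
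&\le\frac{n+d-1}{n+1}\,T_P\le\frac A\delta=S(v).
\end{align*}
So \eqref{eq:cone} holds, $T_R=dT_P$ and $A=nT_P$.

The colength of the ideal $(v\ge s)$ at $z$ can be computed with polynomials on $\bA^n$. It is thus at most the number of lattice points of $\bR_{\ge0}\Delta$ with $\alpha<s$. Since $\vol(\Delta)=1/n!$, the local volume of $v$ satisfies $\vol(v)\le T_P^{-n}$, that is, $A^n\vol(v)\le n^n$. At a smooth point, the minimum of the normalized volume is $n^n$ \cite{dFEM04}, and the minimizer is unique up to scaling \cite[Theorem 1.1]{XZ21}. So we may assume that $v=\ord_z$. Then $T_P=1$ and $T_R=d$.

\smallskip
\noindent\textbf{Step 3.} Let $H$ be the tangent hyperplane section at $z$. A prime divisor $D\subset X$ has $\mult_zD\le\deg D$, with equality only if it is a cone with vertex $z$. If $D\not\subset H$, then $2\mult_zD\le\deg D$ by B\'ezout's theorem. Let $H_1,\ldots,H_r$ be the components of $H$ which are cones with vertex $z$. On all other prime divisors, $\mult_z/\deg$ is bounded by a constant less than $1$.

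Since $T_R=d$, there are effective $\bQ$-divisors equivalent to $L$ whose multiplicity at $z$ tends to their degree $d$. The degree of their part outside the $H_i$ tends to zero. In the limit, $L\equiv\sum c_iH_i$ with $c_i\ge0$. In particular $r\ge1$.

If $n\ge3$, then $H$ is irreducible by the Lefschetz theorem, so it is a cone. If $n=2$, the $H_i$ are lines with $H_i^2=2-d$ and $H_iH_j=1$, and $\sum c_i=d$. From $1=L\cdot H_i=d-(d-1)c_i$ we get $c_i=1$. Hence $r=d$, and $H$ is again a cone with vertex $z$.
\end{proof}

\begin{thebibliography}{dFEM04}

\bibitem[AZ22]{AZ22} H.~Abban and Z.~Zhuang, \emph{K-stability of Fano varieties via admissible flags}, Forum Math. Pi \textbf{10} (2022), e15.

\bibitem[AZ23]{AZ23} H.~Abban and Z.~Zhuang, \emph{Seshadri constants and K-stability of Fano manifolds}, Duke Math. J. \textbf{172} (2023).

\bibitem[BJ20]{BJ20} H.~Blum and M.~Jonsson, \emph{Thresholds, valuations, and K-stability}, Adv. Math. \textbf{365} (2020), 107062.

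\bibitem[CFST26]{CFST26} L.~Campo, K.~Fujita, T.~Sano and L.~Tasin, \emph{K-stability of Fano weighted hypersurfaces via plt flags and convex geometry}, arXiv:2601.02974.

\bibitem[dFEM03]{dFEM03} T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a}, \emph{Bounds for log canonical thresholds with applications to birational rigidity}, Math. Res. Lett. \textbf{10} (2003).

\bibitem[dFEM04]{dFEM04} T.~de Fernex, L.~Ein and M.~Musta\c{t}\u{a}, \emph{Multiplicities and log canonical threshold}, J. Algebraic Geom. \textbf{13} (2004).

\bibitem[EKL95]{EKL95} L.~Ein, O.~K\"uchle and R.~Lazarsfeld, \emph{Local positivity of ample line bundles}, J. Differential Geom. \textbf{42} (1995).

\bibitem[Fuj19]{Fuj19} K.~Fujita, \emph{K-stability of Fano manifolds with not small alpha invariants}, J. Inst. Math. Jussieu \textbf{18} (2019).

\bibitem[FO18]{FO18} K.~Fujita and Y.~Odaka, \emph{On the K-stability of Fano varieties and anticanonical divisors}, Tohoku Math. J. \textbf{70} (2018).

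\bibitem[JM12]{JM12} M.~Jonsson and M.~Musta\c{t}\u{a}, \emph{Valuations and asymptotic invariants for sequences of ideals}, Ann. Inst. Fourier \textbf{62} (2012).

\bibitem[JoM08]{JoM08} S.-Y.~Jow and E.~Miller, \emph{Multiplier ideals of sums via cellular resolutions}, Math. Res. Lett. \textbf{15} (2008).

\bibitem[KK12]{KK12} K.~Kaveh and A.~G.~Khovanskii, \emph{Newton--Okounkov bodies, semigroups of integral points, graded algebras and intersection theory}, Ann. of Math. \textbf{176} (2012).

\bibitem[KM98]{KM98} J.~Koll\'ar and S.~Mori, \emph{Birational geometry of algebraic varieties}, Cambridge University Press, 1998.

\bibitem[Laz04]{Laz04} R.~Lazarsfeld, \emph{Positivity in algebraic geometry II}, Springer, 2004.

\bibitem[LX26]{LX26} K.~Liu and H.~Xu, \emph{K\"ahler--Einstein metrics on quartic hypersurfaces}, arXiv:2611.38927.

\bibitem[Puk02]{Puk02} A.~V.~Pukhlikov, \emph{Birationally rigid Fano hypersurfaces}, Izv. Math. \textbf{66} (2002).

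\bibitem[ST24]{ST24} T.~Sano and L.~Tasin, \emph{Delta invariants of weighted hypersurfaces}, arXiv:2408.03057.

\bibitem[Tak06]{Tak06} S.~Takagi, \emph{Formulas for multiplier ideals on singular varieties}, Amer. J. Math. \textbf{128} (2006).

\bibitem[Xu20]{Xu20} C.~Xu, \emph{A minimizing valuation is quasi-monomial}, Ann. of Math. \textbf{191} (2020).

\bibitem[XZ21]{XZ21} C.~Xu and Z.~Zhuang, \emph{Uniqueness of the minimizer of the normalized volume function}, Camb. J. Math. \textbf{9} (2021).

\end{thebibliography}

\end{document}
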